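\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Crystallization of normalized ground states]{Crystallization of normalized ground states of the Chern--Simons--Schr\"odinger system}
\author{Claude}
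\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ground states of prescribed mass of the planar Chern--Simons--Schr\"odinger system form a triangular vortex crystal when a repulsive power nonlinearity dominates. This covers every mass supercritical repulsion at high density, and strong cubic repulsion at every density. On a flat torus the energy per flux quantum is at least that of a hexagonal cell with one vortex. Equality holds only for the crystal, and the excess energy controls the local distance to it. The result is exact at positive core size and uniform in the number of vortices. In a box, the defects of a ground state are of the order of the perimeter. In the whole plane, for cubic repulsion, we identify the Thomas--Fermi constant and prove local crystallization at large mass, both in a trap and for self-bound states. The proof uses the universal optimality of the triangular lattice.

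\medskip
\noindent{\it Keywords:} Chern--Simons--Schr\"odinger system; Normalized solutions; Symmetry breaking; Vortex lattice; Anyons.

\noindent{\it MSC:} 35Q55, 35J20, 35B06, 35Q56.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the planar Chern--Simons--Schr\"odinger system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
iD_t\varphi+(D_1D_1+D_2D_2)\varphi&=\gamma|\varphi|^{q-2}\varphi-\lambda|\varphi|^{p-2}\varphi,\\
\partial_tA_1-\partial_1A_0&=-\operatorname{Im}(\bar\varphi D_2\varphi),\\
\partial_tA_2-\partial_2A_0&=\operatorname{Im}(\bar\varphi D_1\varphi),\\
\partial_1A_2-\partial_2A_1&=-\tfrac12|\varphi|^2,
\end{aligned}\right.
\end{equation}
where $D_t=\partial_t+iA_0$, $D_j=\partial_j+iA_j$, and
\[
q\ge4,\qquad 2<p<q,\qquad \gamma>0,\qquad \lambda\in\R .
\]
With a cubic nonlinearity, \eqref{sys} is the model of Jackiw and Pi \cite{JP}. It also gives the mean-field description of a gas of almost bosonic anyons \cite{LR,AEG}. In the Coulomb gauge, $A=(A_1,A_2)$ is determined by the density. The standing waves $e^{i\alpha t}u(x)$ of prescribed mass, or normalized solutions, are then the critical points of
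\[
E(u)=\frac12\int|D_1u|^2+|D_2u|^2\,dx+\frac\gamma q\int|u|^q\,dx-\frac\lambda p\int|u|^p\,dx
\]
on $S(c)=\{u\in H^1:\int|u|^2=c\}$. We call the minimizers ground states.

Much of the variational theory of \eqref{sys} concerns radial functions, see \cite{BHS,PR,LL}. Gou and Zhang \cite{GZ} studied the normalized problem without this restriction. For $\gamma=0$, $\lambda>0$ and $2<p<4$ they showed that ground states of small mass exist, are radial, and are unique up to symmetries. They left large masses open and conjectured that the symmetry breaks there.

In the theory of anyons there is a much more precise expectation for large mass. By the last equation in \eqref{sys}, a state of mass $c$ carries $c/4\pi$ quanta of magnetic flux. A ground state should screen each quantum with one vortex, and the vortices should form a triangular lattice. Correggi, Lundholm and Rougerie \cite{CLR} proved that the thermodynamic limit exists and derived a Thomas--Fermi theory, whose constant remained unidentified. The lattice was observed numerically in \cite{CDLR,AEG}, and Komargodski et al.\ \cite{KLN} argue that this crystal is the ground state of the anyon gas near bosonic statistics. As far as we know, there was no proof of crystallization for any value of the parameters.

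For point particles the corresponding problem was settled recently, when OpenAI \cite{OAI} proved the conjecture of Cohn and Kumar \cite{CK} that the triangular lattice is universally optimal. By \cite{PS} the lattice then minimizes the Coulomb energy which Sandier and Serfaty \cite{SS12} derived from the Ginzburg--Landau model as the core size tends to zero. Subsequent work treats Coulomb systems \cite{MS,Rig}, the liquid drop model \cite{Drop} and the lowest Landau level \cite{DS,LLL}. These results do not decide the question for \eqref{sys}. At positive core size the energy is not a sum of pair interactions, and a limit theorem cannot exclude a small density of defects. Moreover, no external field fixes the density of vortices, since the field is produced by the unknown itself.

\medskip
\noindent{\bf Statement of main results.} Consider a state of mean density $\varrho$, and write
\begin{equation}\label{scal}
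u(x)=\sqrt\varrho\,\tilde u\big(x\sqrt{\varrho/4\pi}\big),\qquad A(x)=-\sqrt{\varrho/4\pi}\,\tilde A\big(x\sqrt{\varrho/4\pi}\big).
\end{equation}
We drop the tildes and put $D=\nabla-iA$, $\rho=|u|^2$ and $b=\curl A/2\pi$. The domain now has area $N=c/4\pi$, and the constraints become
\begin{equation}\label{adm}
b=\rho,\qquad \int\rho=N.
\end{equation}
Set
\begin{gather*}
\eps^{-2}=4\pi\gamma\varrho^{(q-4)/2},\qquad \eta=\lambda\gamma^{-1}\varrho^{(p-q)/2},\\
W_r(\rho)=\tfrac2r(\rho^{r/2}-1)-(\rho-1),\qquad W=W_q-\eta W_p .
\end{gather*}
Then $E=\varrho\big(F+N\eps^{-2}(\frac1q-\frac\eta p)\big)$, where
\[
F(u,A)=\int e(u,A),\qquad e(u,A)=\frac12|Du|^2+\frac1{2\eps^2}W(\rho).
\]
We shall assume that $\eps$ and $|\eta|$ are small. For $q>4$ this holds for all $\gamma>0$ and $\lambda\in\R$ once $\varrho$ is large. For $q=4$ it holds when $\gamma$ is large and either $\lambda=0$ or $\varrho$ is large.

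A \emph{configuration} on a flat torus $\T=\R^2/\Gamma$ of area $N$ consists of a section $u$ and a connection $A$, both of class $H^1$, of a Hermitian line bundle over $\T$. It is \emph{admissible} if \eqref{adm} holds. Let $\Lambda=\ell(\mathbb Z+e^{i\pi/3}\mathbb Z)$, $\ell=(2/\sqrt3)^{1/2}$, be the triangular lattice of covolume one. The \emph{crystal} $(u_*,A_*)$ is a minimizer of $F$ among the admissible configurations on $\R^2/\Lambda$ with sixfold symmetry, see Section \ref{vort}. It vanishes exactly on $\Lambda$, with degree one. Its energy per cell is $e_*=\pi|\log\eps|+O(1)$. We measure the local distance of a density to the crystal by
\[
\sd_R(\rho;y)=\min\Big\{1,\ \inf_\sigma\big\|\rho-|u_*|^2\circ\sigma\big\|^2_{L^2(B_R(y))}\Big\},
\]
where $\sigma$ ranges over the rigid motions of the plane.

\begin{thm}\label{main}
There is $\eps_0=\eps_0(p,q)>0$ such that the following holds if $\eps+|\eta|\le\eps_0$. For every flat torus $\T$, every admissible configuration on $\T$ and every $R\ge1$,
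\[
F(u,A)\ge Ne_*+\eps R^{-10}\int_\T\sd_R(\rho;y)\,dy .
\]
Moreover, $F(u,A)=Ne_*$ if and only if $(u,A)$ is the crystal, up to a rigid motion and a gauge transformation.
\end{thm}

The threshold $\eps_0$ does not depend on the torus. Thus the ground state energy per flux quantum of the infinite gas is exactly $e_*$. As an example, fix $q>4$, $\gamma>0$, $\lambda\in\R$ and a hexagonal torus. For every large integer $n$, each ground state of mass $4\pi n^2$ is a perfect triangular lattice of $n^2$ vortices.

In a box the crystal is disturbed only by an amount proportional to the perimeter.

\begin{thm}\label{box}
Fix $\varrho$ such that $\eps+|\eta|\le\eps_0$. Let $u_c$ minimize $E$ among the functions in $S(c)$ which vanish outside a square of area $c/\varrho$. After the scaling \eqref{scal}, which turns the square into a square $Q$ of area $N$, we have
\[
\int_Qe(u_c,A)=Ne_*+O(\sqrt N),\qquad \int_Q\sd_R(|u_c|^2;y)\,dy=O(R^{10}\sqrt N)
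\]
as $c\to\infty$, uniformly in $R\ge1$.
\end{thm}

In the whole plane we take $q=4$ and $\lambda=0$, so that $\eps$ does not depend on the density. In the original variables, we minimize $E(u)+c^2\mathcal N(|u|^2/c)$ on $S(c)$, where
\[
\mathcal N(\rho)=\int|x|^2\rho\,dx\qquad\text{or}\qquad \mathcal N(\rho)=-\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\]
The first choice is a fixed harmonic trap, after a dilation. The second is a mass subcritical attraction, and the problem is then invariant under all rigid motions. Define
\[
\mathcal T(\rho)=\frac{e_*+\pi\gamma}{4\pi}\int\rho^2+\mathcal N(\rho)\qquad\text{for }\rho\ge0,\ \int\rho=1 .
\]
We write $\sd_R(u;y,\varrho)$ for $\sd_R(\tilde\rho;0)$, where $\tilde\rho(x)=\varrho^{-1}|u(y+x\sqrt{4\pi/\varrho})|^2$.

\begin{thm}\label{plane}
There is $\gamma_0$ such that, for $q=4$, $\lambda=0$ and each fixed $\gamma\ge\gamma_0$,
\[
\inf_{u\in S(c)}\big(E(u)+c^2\mathcal N(|u|^2/c)\big)=c^2\big(\min\mathcal T+o(1)\big)\qquad\text{as }c\to\infty .
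\]
Let $u_c$ be ground states, or any states whose energy is within $o(c^2)$ of the infimum. Up to a subsequence and translations, $|u_c|^2/c$ converges weakly in $L^2$ to a minimizer $\rho_{\rm TF}$ of $\mathcal T$, and
\[
\int\sd_R\big(u_c;y,c\rho_{\rm TF}(y)\big)\,\rho_{\rm TF}(y)\,dy\to0\qquad\text{for every }R\ge1 .
\]
\end{thm}

So near most points the state looks like the crystal of the local density. In particular it is not radial about any point.

\begin{rem}
The constants $\eps_0$ and $\gamma_0$ come from compactness arguments and are not explicit. We do not treat $\gamma=0$, which is the setting of \cite{GZ} and \cite{CLR}, or the cubic coupling $\gamma=1$ of \cite{KLN}. All three theorems depend on the computer-assisted theorem of \cite{OAI}, which enters only through Lemma \ref{UO}.
\end{rem}

The proof of Theorem \ref{main} has three steps. First we turn universal optimality into a stability estimate that counts defects linearly. A compactness argument transfers such an estimate to the Gaussians from a short-range potential like those of Theil \cite{Th}. Next we replace the Gauss law $b=\rho$ by a penalty. This makes local changes of the flux possible, and they show that minimizers have separated vortices of degree one. As in the selection principle of \cite{CL}, the distance to the crystal is built into the penalized functional. Finally we glue copies of the crystal around these vortices and expand a Lagrangian whose multiplier is the glued potential $A_0$. Every error is a small multiple of the defect, and not just of the number of vortices. This is why the result is exact.

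\medskip
\noindent{\bf Structure of the paper.} Section \ref{prel} collects the tools. Section \ref{pts} treats point configurations. Section \ref{vort} describes the vortices and constructs the crystal. Section \ref{pen} introduces the penalized problem. Theorem \ref{main} is proved in Section \ref{per}, and Theorems \ref{box} and \ref{plane} in Section \ref{app}. The Appendix proves two lemmas on the radial vortex.

\medskip
\noindent{\bf Notation.} We write $L=|\log\eps|$, $\ip zw=\operatorname{Re}\bar zw$, $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\langle x\rangle=1+|x|$. Rigid motions preserve orientation. We fix a smooth radial nonincreasing function $\chi$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. The letters $C$ and $\kappa$ denote large and small positive constants.

\section{Preliminary results}\label{prel}

Since $0\le W_p\le CW_q$ and $q\ge4$, for small $|\eta|$ we have
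\begin{equation}\label{W}
\tfrac12W_q\le W\le2W_q,\qquad W_q(\rho)\ge\kappa(\rho-1)^2,\qquad W''\ge\kappa\ \text{ on }[\tfrac14,4].
\end{equation}
Put $f=|u|$, $j=\ip{iu}{Du}$ and, where $u\ne0$, $a=j/\rho$. Then $|Du|^2=|\nabla f|^2+\rho|a|^2$. If $u$ has degree $n$ on the boundary of a disc $B$, the circulation of $a$ there is $2\pi(n-\int_Bb)$.

If $X\subset\R^2$ is a locally finite $\Gamma$-periodic set, $\#X$ denotes its number of points in a period. Sums over $x$ run over one period of $X$, and sums over $y$ run over all of $X$. The next statement is the main theorem of \cite{OAI} for periodic sets, after a dilation.

\begin{lem}\label{UO}
Let $\phi(x)=e^{-\pi\alpha|x|^2}$ with $\alpha>0$, or a positive superposition of such functions. If $t=\#X/|\T|>0$, then
\[
\sum_x\sum_{y\ne x}\phi(x-y)\ge\#X\sum_{k\in\Lambda\setminus\{0\}}\phi(k/\sqrt t).
\]
\end{lem}

We use the ball construction of Jerrard \cite{Je} and Sandier \cite{Sa} through the following consequence of \cite[Theorem 4.1]{SS07}.

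\begin{lem}\label{ball}
Let $\eps'$ be smaller than a universal constant, and assume that
\[
\int_{B_{s+1}}|Du|^2+(\curl A)^2+\eps'^{-2}(1-\rho)^2\le\eps'^{-1/2}.
\]
Suppose that $|u|\ge\frac12$ on $B_{s+1}\setminus B_s$, with degree $n$. Then there is a union $Z$ of discs, of total radius at most $\frac18$, such that
\[
\frac12\int_{Z\cap B_{s+1}}|Du|^2+\frac{(\curl A)^2}{64}+\frac{(1-\rho)^2}{2\eps'^2}\ge\pi|n|\Big(\log\frac1{\eps'|n|}-C\Big),
\]
where $C$ is universal.
\end{lem}

The \emph{radial extension} of $(u,A)$ from $B_s$ to $B_{s+1}$, for $s\ge1$, is the pull-back of its boundary values by the radial projection. On the annulus it has no curvature, and its energy is at most $C\int_{\partial B_s}e$. When we glue configurations, we use that a connection in $L^2$ with curvature in $L^2$ is of class $H^1$ in a Coulomb gauge.

The equation
\begin{equation}\label{GL}
\Delta u=W_q'(|u|^2)u\qquad\text{in }\R^2
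\end{equation}
has a solution $V=f_0(r)e^{i\theta}$ with $f_0(0)=0$, $f_0'>0$ on $[0,\infty)$ and $1-f_0=O(r^{-2})$, see \cite{INSZ}. The next two lemmas adapt arguments of Mironescu \cite{Mi96,Mi95} and of del Pino, Felmer and Kowalczyk \cite{DFK} for $q=4$. They are proved in the Appendix.

\begin{lem}\label{class}
Let $u$ solve \eqref{GL}, with $|u|\to1$ at infinity and degree $d\in\{0,1\}$. Assume that $\int W_q(|u|^2)<\infty$ and $\frac12\int_{B_r}|\nabla u|^2\le\pi d\log r+C$ for large $r$. If $d=0$, then $u$ is a constant of modulus one. If $d=1$, then $u$ is a translate of $e^{i\theta_0}V$.
\end{lem}

\begin{lem}\label{coer}
For $v\in H^1(B_T)$ let
\[
Q_T(v)=\int_{B_T}|\nabla v|^2+W_q'(f_0^2)|v|^2+2W_q''(f_0^2)\ip Vv^2-\int_{\partial B_T}\frac{f_0'}{f_0}|v|^2 .
\]
For every $\delta>0$ there are arbitrarily large $T$, and constants $\kappa_T,C_T>0$, such that
\[
Q_T(v)+\delta\int_{\partial B_T}\ip Vv^2\ge\kappa_T\|v\|_{H^1(B_T)}^2-C_T\Big|\int_{B_T}\ip{iV}v\Big|^2-C_T\Big|\int_{B_T}\ip Vv\nabla\chi\Big|^2 .
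\]
\end{lem}

\section{The stability of the triangular lattice}\label{pts}

In this section $X$ is any locally finite periodic set, and the constants do not depend on $X$ or $\Gamma$. Let $\tau=10^{-3}$. Two points are \emph{neighbours}, written $x\sim y$, if $0<|x-y|<3\ell/2$. A point $x$ is \emph{regular} if it has exactly six neighbours, one within distance $\tau$ of each vertex of a regular hexagon with centre $x$ and side $\ell$. Define
\[
\delta(x)=\sum_{y\sim x}(|x-y|-\ell)^2\ \text{ if $x$ is regular},\qquad \delta(x)=1+\#\{y:y\sim x\}\ \text{ otherwise}.
\]
The \emph{defect} of $X$ is $\cD=\cD_0+|\mathcal S|+\fn$, where
\[
\cD_0=\sum_x\delta(x),\qquad \mathcal S=\sum_{x\text{ regular}}\ \sum_{y\sim x}(|x-y|-\ell),\qquad \fn=\big|\#X-|\T|\big|.
\]
To a regular point we attach the frame $\sigma_x(z)=x+e^{i\theta}z$, where $6\theta=\arg\sum_{y\sim x}(y-x)^6$. It is defined up to the rotations that preserve $\Lambda$. At the other points we put $\sigma_x(z)=x+z$.

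Let $n(z)=\#(X\cap B_{1/4}(z))$. For $R\ge1$ and every periodic $Y\subset X$, we have
\begin{equation}\label{count}
n(z)^2\le1+\sum_{y\in B_{1/4}(z)}\delta(y),\qquad \sum_{x\in Y}\#(X\cap B_R(x))\le CR^2\int_{\{z\in\T:\,\dist(z,Y)\le R+1\}}n^2 .
\end{equation}
The second inequality follows from $2n(z)n(z')\le n(z)^2+n(z')^2$.

\begin{lem}\label{rigid}
Let $R\ge1$ and $\delta_R(x):=\sum_{|y-x|<10R}\delta(y)\le\kappa R^{-4}$. Then there are vectors $w_k$, $k\in\Lambda\cap B_{3R}$, with $w_0=0$ and $|w_k|\le CR^2\delta_R(x)^{1/2}$, such that the points $\sigma_x(k+w_k)$ belong to $X$ and include all of $X\cap B_{2R}(x)$.
\end{lem}

\begin{proof}
All points of $X\cap B_{10R}(x)$ are regular. Such a point and two consecutive neighbours form a triangle of neighbours, and in $B_{5R}(x)$ its sides are $\ell+O(\delta_R(x)^{1/2})$. Join $0$ to $k$ by a shortest lattice path and follow the corresponding path of neighbours in $X$. The error in direction grows by $O(\delta_R(x)^{1/2})$ at each of the $O(R)$ steps, which gives the bound on $w_k$. A further point of $X\cap B_{2R}(x)$ would lie within $0.7\ell$ of one of the regular points just found. This is impossible.
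\end{proof}

A \emph{site function} of range $R\ge10$ and size $B$ is a quantity $\Phi(x,X)$ with two properties. First, $|\Phi(x,X)|\le B\,\#(X\cap B_R(x))$ for the sets $X$ under consideration. Second, suppose that in $B_R(x)$ the set $X$ is the image of $\{k+w_k:k\in\Lambda\}$, with $|w_k|\le\tau/10$, under a rigid motion sending $w_0$ to $x$. Then $\Phi(x,X)$ is a fixed $C^2$ function of $(w_k)_{|k|\le R+1}$, which is bounded by $B$ together with its partial derivatives and is unchanged by rigid motions of the perturbed lattice.

The next lemma says that the first order variations of a site function cancel in the sum.

\begin{lem}\label{null}
Every site function satisfies $\big|\sum_x\Phi(x,X)-\#X\,\Phi(0,\Lambda)\big|\le CBR^C\cD$.
\end{lem}

\begin{proof}
Call $x$ good if $\delta_{10R}(x)\le\kappa R^{-4}$, with $\kappa$ so small that Lemma \ref{rigid} gives $|w_k|\le\tau/10$. Let $Y$ be the set of points within distance $3R$ of a point that is not good. By Chebyshev's inequality, the $(R+1)$-neighbourhood of $Y$ has area at most $CR^6\cD_0$. Hence \eqref{count} gives
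\begin{equation}\label{bad}
\sum_{x\in Y}\#(X\cap B_R(x))\le CR^8\cD_0 .
\end{equation}

Fix a lattice hexagon between $B_{R+1}$ and $B_{2R}$. For each of its bonds $\beta$, let $\dot\ell_\beta(w)$ be the linearized change of length under the displacement $w$. The path argument of Lemma \ref{rigid} shows that $w$ is within $CR^2\max_\beta|\dot\ell_\beta(w)|$ of an infinitesimal rigid motion. The differential of $\Phi$ at $w=0$ vanishes on such motions. By the Hahn--Banach theorem it therefore equals $\sum_\beta c_\beta\dot\ell_\beta$ with $\sum|c_\beta|\le CBR^4$. After averaging, $c_\beta$ is invariant under the rotation by $\pi/3$. For good $x$, Taylor's formula gives
\[
\Phi(x,X)=\Phi(0,\Lambda)+\sum_\beta c_\beta(\ell^x_\beta-\ell)+O\big(BR^C\delta_{10R}(x)\big),
\]
where $\ell_\beta^x$ is the length of the bond of $X$ that has the label $\beta$ when seen from $x$.

Sum over the good points, which are separated. The errors add up to $O(BR^C\cD_0)$. A bond of $X$ with an end outside $Y$ is seen once from each relative position, so its total coefficient is $\frac13\sum c_\beta$. By \eqref{bad}, the linear terms therefore add up to $\frac16\mathcal S\sum c_\beta+O(BR^C\cD_0)$. The points that are not good are also controlled by \eqref{bad}.
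\end{proof}

We record two applications. The Voronoi cell of a regular point $x$ is determined by its neighbours and lies in $B_\ell(x)$. Take for $\Phi$ its area at regular points and zero elsewhere. This gives
\begin{equation}\label{void}
|\{z\in\T:\dist(z,X)\ge\ell\}|\le C\cD .
\end{equation}
Next, for a radial function $\phi$ put
\[
I_\phi(X)=\sum_x\sum_{y\ne x}\phi(x-y)-\#X\sum_{k\in\Lambda\setminus\{0\}}\phi(k).
\]
Splitting $\phi$ into dyadic pieces, we find a Schwartz seminorm such that
\begin{equation}\label{temp}
|I_\phi(X)|\le\|\phi\|\,\cD\qquad\text{for all radial Schwartz functions }\phi .
\end{equation}

\begin{prop}\label{stab}
There is a radial Schwartz function $m$, with $\hat m(0)=1$ and $\hat m$ supported in $\bar B_1$, with the following property. Let $G$ be the decaying solution of $\Delta G=2\pi(\delta_0-m)$, and let $\psi=-G-G*m$. Then for every $X$,
\[
I_\psi(X)\ge\kappa_0\cD-C_0\fn .
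\]
\end{prop}

Here $\hat m(\xi)=\int m\,e^{-2\pi ix\cdot\xi}dx$. Note that $G-\log|x|$ is smooth, and that $G$ and its derivatives decay rapidly at infinity.

\begin{proof}
Let $\phi_\alpha=e^{-\pi\alpha|x|^2}$, and $\phi_J=\int_J\phi_\alpha\frac{d\alpha}{2\alpha}$ for a set $J$ with $\inf J>0$. For each of these functions, the lattice sum in Lemma \ref{UO} is nonnegative, nondecreasing and smooth in $t$. Hence
\begin{equation}\label{weak}
I_\phi(X)\ge-C_\phi\fn .
\end{equation}

{\bf Step 1:} {\it There are radial $\phi^0,\phi^1\in C_c^\infty$ with $\cD_0+|\mathcal S|\le C(|I_{\phi^0}|+|I_{\phi^1}|)$.}

Let $K_1$ be large. Choose $\phi^0$ supported in $B_{1.6\ell}$ with $\phi^0(\ell)=-1$, $\phi^0(r)\ge-1+K_1(r-\ell)^2$ for $r<3\ell/2$, and $\phi^0\ge0$ elsewhere. Then
\[
I_{\phi^0}\ge\sum_x\big(6-\#\{y:y\sim x\}\big)+K_1\sum_x\sum_{y\sim x}(|x-y|-\ell)^2 .
\]
Fix $\tau'\ll\tau$, and call a pair of neighbours faulty if its distance differs from $\ell$ by more than $\tau'$. Let $Y$ be the set of points within $2\ell$ of a faulty pair. A point outside $Y$ has at most six neighbours, and it is regular if it has six. All pairs in a disc of radius $\frac14$ are faulty. So by \eqref{count}, the sum $\sum_{x\in Y}\#(X\cap B_2(x))$ is at most $C$ times the number of faulty pairs. For large $K_1$ we obtain $I_{\phi^0}\ge\kappa\cD_0$. If $\phi^1$ is supported in $B_{1.4\ell}$ and equals $r-\ell$ for $|r-\ell|\le\tau$, then $I_{\phi^1}=\mathcal S+O(\cD_0)$.

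{\bf Step 2:} {\it We have $I_{\phi_{[1,2]}}\ge\kappa\cD-C\fn$.}

Otherwise, by \eqref{weak}, there are sets $X_i$ for which $\fn/\cD$ and $I_{\phi_{[1,2]}}/\cD$ tend to zero. By \eqref{temp}, along a subsequence $I_\phi(X_i)/\cD(X_i)$ converges to $\Theta(\phi)$, where $\Theta$ is a continuous linear form on the radial Schwartz space. By \eqref{weak}, $\Theta(\phi_\alpha)\ge0$ for all $\alpha$. Since $\Theta(\phi_{[1,2]})=0$, we get $\Theta(\phi_\alpha)=0$ on $[1,2]$. Differentiating at $\alpha=1$, we see that $\Theta$ vanishes on all the functions $|x|^{2l}e^{-\pi|x|^2}$. They span the radial Hermite functions, hence a dense subspace. So $\Theta=0$, and Step 1 gives $\cD(X_i)=o(\cD(X_i))$, a contradiction.

{\bf Step 3:} {\it Conclusion.}

As in \cite{PS}, we write the logarithm as a superposition of Gaussians. For $t\ge1$ take $\hat m(\xi)=\chi(2\xi)e^{-\pi t|\xi|^2/2}$. Then
\[
\hat\psi=\frac{1-\hat m^2}{2\pi|\xi|^2},\qquad \hat\phi_{[1/t,\infty)}=\frac{1-e^{-\pi t|\xi|^2}}{2\pi|\xi|^2}.
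\]
Thus $\psi-\phi_{[1/t,\infty)}\to0$ in the Schwartz space as $t\to\infty$. By Step 2 and \eqref{weak}, $I_{\phi_{[1/t,\infty)}}\ge\kappa\cD-C_t\fn$ with $\kappa$ independent of $t$. In view of \eqref{temp}, it suffices to fix $t$ large.
\end{proof}

From now on $H_X=\sum_{y\in X}G(\cdot-y)$ and $H=H_\Lambda$. The nonzero vectors of the dual lattice of $\Lambda$ have length at least $\ell>1$. Poisson's formula therefore gives $\Delta H=2\pi(\sum_{k\in\Lambda}\delta_k-1)$.

\section{The vortices and the crystal}\label{vort}

In Sections \ref{vort}--\ref{per} we work along a sequence $(\eps,\eta)\to0$ and omit its index. The torus may vary along the sequence.

\begin{defi}
A sequence of configurations is \emph{tame} if, for some $M$, every point is the centre of a disc $\cU$ with radius in $[2,3]$ such that
\begin{gather}
\int_{\partial\cU}e\le M,\qquad \int_{\cU}e\le\pi nL+M,\qquad \int_{\cU}\eps^{-2}W(\rho)+b^2\le M,\label{T1}\\
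-D^2u+\eps^{-2}W'(\rho)u=\mathcal Vu\ \text{ in }\cU,\qquad \|\mathcal V\|_{L^2(\cU)}\le ML^2 .\label{T2}
\end{gather}
Here $n$ is the degree of $u$ on $\partial\cU$, where $|u|\to1$ by the first bound. On $\R^2/\Lambda$ we also allow $\cU$ to be the whole torus, with $n=\int b$.
\end{defi}

The \emph{blow-up} at a point $z$ is $\hat u(x)=u(z+\eps x)$, $\hat A(x)=\eps A(z+\eps x)$. Unless another gauge is specified, it is taken in a Coulomb gauge of $B_1(z)$.

\begin{prop}\label{struct}
For a tame sequence there are $s_0\in(0,\frac12)$ and sets $X\subset\T$, with mutual distances at least $s_0$ and $\#X=\int b$, such that the following holds up to subsequences, in $C^0_{loc}\cap H^1_{loc}$.
\begin{itemize}
\item[(i)] Blow-ups at points of $X$ converge to $e^{i\theta_0}V$, and they satisfy $\int|\hat u|^2\nabla\chi=0$.
\item[(ii)] Blow-ups at points $z$ with $\dist(z,X)/\eps\to\infty$ converge to a constant of modulus one.
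\end{itemize}
\end{prop}

\begin{proof}
In the Coulomb gauge $\|A\|_{H^1(B_1(z))}\le C$, so $\hat A\to0$ in $L^6$. The rescaled potential $\eps^2\mathcal V(z+\eps\,\cdot)$ tends to zero in $L^2$. By \eqref{T1}, $\hat u$ is bounded in $L^q$ on unit discs. Caccioppoli's inequality and \eqref{T2} then bound it in $H^1$, and next in $W^{2,3/2}$, on unit discs. Thus blow-ups are equicontinuous and compact in $C^0_{loc}\cap H^1_{loc}$. Their limits solve \eqref{GL}, have $\int W_q<\infty$, and tend to $1$ in modulus at infinity.

To identify the limits we use the cluster argument of \cite{BBH}. Take any sequence of points $z_1$, the corresponding discs $\cU$, and the radial extensions. Each point where $|u|\le\frac12$ carries a fixed amount of $\eps^{-2}\int W$ within distance $\eps$. After extraction there are therefore points $z_1,\dots,z_J$ and $r_0>0$ such that $|z_i-z_l|/\eps\to\infty$ for $i\ne l$, and $|u|>\frac12$ outside the discs $B(z_i,r_0\eps)$. The degrees $d_i$ around these discs are bounded, so we take them constant. Their sum is $n$.

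Let $r\ge2r_0$ and $r\eps<t<\frac14$. Except for a set of $t$ of bounded measure $dt/t$, the points $z_i$ fall into clusters $\mathcal C$ of diameter at most $t/2$ at mutual distances at least $4t$. Draw the circle of radius $t$ about a fixed point of each cluster. As $t$ varies, these circles sweep out disjoint annuli. The circulation of $a$ on such a circle is $2\pi d_{\mathcal C}+O(t)$, where $d_{\mathcal C}$ is the degree of the cluster. The Cauchy--Schwarz inequality gives
\[
\frac12\oint\rho|a|^2\ge\frac{\pi d_{\mathcal C}^2}t-C-\frac C{t^2}\oint|1-\rho| .
\]
Since $\|1-\rho\|_2\le C\eps$, the integral in $t$ of the last term is bounded. Comparing with \eqref{T1}, we get for small $\eps$
\[
\sum_i\int_{B(z_i,r\eps)}e+\pi\int\sum_{\mathcal C}d_{\mathcal C}(d_{\mathcal C}-1)\frac{dt}t\le\pi n\log r+C,
\]
with $C$ independent of $r$. Every $z_i$ is a cluster by itself on a range of $t$ of unbounded measure, so $d_i\in\{0,1\}$. For the same reason, the distance between two points of degree one does not tend to zero. The bound on circles also gives $\int_{B(z_i,r\eps)}e\ge\pi d_i\log r-C$ for each $i$. Hence $\int_{B(z_1,r\eps)}e\le\pi d_1\log r+C$, and Lemma \ref{class} applies to the limit at $z_1$.

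Every limit of blow-ups is thus a unimodular constant or a translated vortex. It follows that the zeros of $u$ form groups of diameter $o(\eps)$ and degree one, at mutual distances bounded below. Their number is the degree $\int b$ of the bundle. Since $f_0$ is increasing, $\chi*f_0^2$ has a strict minimum at $0$. So $z\mapsto\int\chi((\cdot-z)/\eps)\rho$ has a local minimum within $o(\eps)$ of each group. We let $X$ consist of one such point for each group.
\end{proof}

We now define the crystal. Consider the functions $u\in H^1_{loc}(\R^2)$ such that
\[
u(x+k)=\pm e^{i\pi k^\perp\cdot x}u(x)\quad(k\in\Lambda),\qquad u(e^{i\pi/3}x)=e^{i\pi/3}u(x),\qquad \int_{\R^2/\Lambda}\rho=1,
\]
with the sign $+$ exactly when $k\in2\Lambda$. Put $A=\pi x^\perp+2\pi\nabla^\perp\Delta^{-1}(\rho-1)$. By the direct method $F$ has a minimizer $(u_*,A_*)$ in this class, and $e_*$ is its energy. A star marks the quantities attached to it.

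\begin{prop}\label{crys}
As $(\eps,\eta)\to0$ the following holds.
\begin{itemize}
\item[(i)] We have $e_*=\pi L+O(1)$ and $\|\rho_*-1\|_2=O(\eps)$. There are a periodic function $\Psi_*$ with sixfold symmetry and a number $\mu_*=O(L)$ such that
\begin{equation}\label{EL}
-D_*^2u_*+\big(\eps^{-2}W'(\rho_*)+4\pi\Psi_*-2\mu_*\big)u_*=0,\qquad j_*=\nabla^\perp\Psi_* .
\end{equation}
\item[(ii)] Proposition \ref{struct} holds with $X=\Lambda$ and with convergence in $C^1_{loc}$. The function $u_*$ is uniformly bounded and vanishes only on $\Lambda$.
\item[(iii)] $\Psi_*\to H$ in $W^{1,3/2}(\R^2/\Lambda)$. On compact sets disjoint from $\Lambda$, the functions $(f_*-1)/\eps$, $a_*-\nabla^\perp H$ and $\Psi_*-H$ tend to zero with all derivatives.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $\sigma$ be the Weierstrass sigma function of $\Lambda$. A multiple of $\min\{1,\dist(\cdot,\Lambda)/\eps\}\,\sigma/|\sigma|$ is a competitor, and it gives $e_*\le\pi L+C$. Put $P=\int W(\rho_*)/2\eps^2$. Then $\|A_*-\pi x^\perp\|_{H^1}\le C\eps\sqrt L$, so replacing $A_*$ by $\pi x^\perp$ changes the energy by $o(1)$. The angular modes of $u_*$ are congruent to $1$ modulo $6$. Therefore
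\[
e_*\ge P+\frac12\int_{\eps<|x|<1/2}\frac{(1-\pi|x|^2)^2}{|x|^2}\rho_*-o(1)\ge P+\pi L-C-C\sqrt P .
\]
This gives $P\le C$ and the estimate for $e_*$.

By symmetric criticality, $u_*$ is also critical without the rotation constraint. Let $\Delta\Psi_*=\curl j_*$ and $\int\Psi_*=\int H$. The variation of $A$ contributes $-\int j_*\cdot\delta A=2\pi\int\Psi_*\delta\rho$, which yields the first equation in \eqref{EL}. It implies $\dv j_*=0$, and $j_*$ has mean zero by symmetry. The second equation follows. Moreover $\|\Psi_*\|_4\le C+C\|j_*\|_{4/3}\le C\sqrt L$. Testing \eqref{EL} with $u_*$ and using $\rho W_r'=\frac r2W_r+(\frac r2-1)(\rho-1)$, we find $\mu_*=O(L)$.

(ii) By (i) the sequence is tame, with $\cU$ the whole torus. Hence $b_*=\rho_*$ is bounded. Since $\eps^2\Psi_*(z+\eps\,\cdot)\to0$ in $L^4$, blow-ups are bounded in $W^{2,4}_{loc}$. There is thus a single nondegenerate zero in each cell, and $u_*(0)=0$ by symmetry.

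(iii) On a disc away from $\Lambda$ we have $\rho_*\to1$ uniformly, and
\[
\dv(\rho_*^{-1}\nabla\Psi_*)=-2\pi\rho_*,\qquad -\eps^2\Delta f_*+W'(\rho_*)f_*=\eps^2\big(2\mu_*-4\pi\Psi_*-|a_*|^2\big)f_* .
\]
We bootstrap as in \cite{BBH93}, shrinking the disc at each step. For $2\le t<\infty$ we use the interior estimate $\|h\|_t\le C\eps^2(\|k\|_t+\|h\|_t)$ for solutions of $-\eps^2\Delta h+\omega h=\eps^2k$ with $\omega\ge\kappa$. The first equation is a small perturbation of Laplace's equation, so $\|\Psi_*\|_{W^{1,t}}\le L^C$. Suppose that $\|\Psi_*\|_{W^{l+1,t}}\le L^C$ for all $t$, and that the derivatives of $f_*-1$ of order less than $l$ are $O(\eps^2L^C)$ in every $L^t$. Differentiating the second equation $l$ times gives $\|f_*-1\|_{W^{l,t}}\le\eps^2L^C$. The same equation then gives $\|f_*\|_{W^{l+2,t}}\le L^C$, and the first gives $\|\Psi_*\|_{W^{l+2,t}}\le L^C$. By induction, $(f_*-1)/\eps$ and $(\rho_*-1)a_*$ tend to zero with all derivatives.

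On the whole torus,
\[
\Delta(\Psi_*-H)=\curl\big((\rho_*-1)a_*\big)+2\pi(1-\rho_*).
\]
By (ii), $|a_*|\le C/|x|$ in $B_\eps$, and outside $B_\eps$ the $L^2$ norm of $a_*$ is $O(\sqrt L)$. Also $\|\rho_*-1\|_6\le C\eps^{1/3}$. So $(\rho_*-1)a_*\to0$ in $L^{3/2}$, and elliptic regularity finishes the proof.
\end{proof}

\section{The penalized problem}\label{pen}

We now allow all configurations on $\T$, on bundles of any degree, and $N=|\T|$ need not be an integer. Put
\[
g=b-\rho,\qquad \mathsf m=\int_\T(\rho-1),\qquad \mathcal P(g)=\int_\T g^2+\int_\T\|g\|_{L^2(B_1(y))}\,dy .
\]
For $K\ge2$ and $R\ge1$ define
\[
\cG(u,A)=F(u,A)-\pi L\int_\T(b-1)+L^2|\mathsf m|+K\mathcal P(g)-\eps R^{-10}\int_\T\sd_R(\rho;y)\,dy .
\]
The three middle terms vanish on admissible configurations. So Theorem \ref{main} follows from the next statement.

\begin{thm}\label{strong}
There are $K$ and $\eps_0$, depending only on $p$ and $q$, such that for $\eps+|\eta|\le\eps_0$ every configuration satisfies $\cG\ge Ne_*$. Equality holds only for the crystal, up to rigid motions and gauge.
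\end{thm}

If $\cG\le Ne_*$, then Young's inequality gives
\begin{equation}\label{glob}
F+\int g^2\le CNL^2 .
\end{equation}
The degree $\int b$ is then bounded, and the direct method in the Coulomb gauge provides a minimizer of $\cG$. The quotient $\cG/N$ is unchanged when a configuration is lifted to $\R^2/k\Gamma$. We may therefore assume that the injectivity radius $r_\T$ is large:
\begin{equation}\label{large}
r_\T\ge10R+L^2+(\log N)^2 .
\end{equation}

\begin{lem}\label{tame}
Fix $K\ge2$. Every sequence of minimizers of $\cG$ satisfying $\cG\le Ne_*$ and \eqref{large} is tame.
\end{lem}

\begin{proof}
In this proof $M$ denotes constants that depend on $K$. Fix a centre. For $s<r_\T$ put
\[
\mathcal E(s)=\int_{B_s}e,\qquad P(s)=\int_{B_s}\frac{W(\rho)}{2\eps^2},\qquad \beta(s)=\int_{\partial B_s}e .
\]

{\bf Step 1:} {\it Removing the vortices from a disc.}

For almost every $s\ge1$ there is a unit section $\nu$ over $\partial B_s$ with
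\[
\int_{\partial B_s}|D_\tau\nu|^2\le C\beta(s),\qquad |u-\nu|\le C\big|1-|u|\big|,
\]
where $D_\tau$ is the tangential derivative. Indeed, consider the arcs $J$ of $\{|u|<\frac34\}$ that contain a point where $|u|\le\frac12$. Outside them take $\nu=u/|u|$. On each of them interpolate with $|D_\tau\nu|\le\pi/|J|$, and note that $\int_J|D_\tau u|^2\ge1/(4|J|)$. If $|u|<\frac34$ on the whole circle, take any $\nu$ with $|D_\tau\nu|\le1/s$.

Write $D_\tau\nu=-i\mathsf a\nu$ and $u=z\nu$, and let $n(s)$ be the degree of $\nu$. Then
\begin{equation}\label{deg}
n=\int_{B_s}b-\frac1{2\pi}\int_{\partial B_s}\mathsf a,\qquad |n|\le Cs\|b\|_{L^2(B_s)}+C\sqrt{s\beta}.
\end{equation}
Glue a trivial bundle over $B_s$ along $\nu$, and define on it
\[
u'=1+\Big(1-\frac{s-r}\eps\Big)_+\big(z(\theta)-1\big),\qquad A'=\chi\big(4(s-r)\big)\,s\,\mathsf a(\theta)\,d\theta .
\]
By \eqref{W}, $W(|u'|^2)\le CW(|z|^2)$ and $|z-1|^2\le CW(|z|^2)$. In the layer $s-r<\eps$, the tangential derivative of $u'$ is $s/r$ times a convex combination of $D_\tau u$ and $D_\tau\nu$. Hence
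\[
\int_{B_s}e(u',A')+b'^2\le C\beta,\qquad \int_{B_s}(b-b')=n .
\]
We compare the values of $\cG$. The term $L^2|\mathsf m|$ changes by at most $CL^2\eps s(\sqrt P+\sqrt\beta)$, and the term with $\sd_R$ by at most $Cs^2$. Moreover,
\[
\mathcal P(g')\le\mathcal P(g)-\int_{B_s}g^2+C(\beta+s^2),\qquad \int_{B_s}b^2\le2\int_{B_s}g^2+Cs^2+C\eps^2P .
\]
Minimality therefore gives
\begin{equation}\label{comp}
\mathcal E(s)-\frac14P(s)+\int_{B_s}b^2\le\pi n(s)L+M\big(\beta(s)+s^2\big).
\end{equation}

{\bf Step 2:} {\it A rough bound.}

By \eqref{deg} and \eqref{comp},
\[
\mathcal E(s)+\int_{B_s}b^2\le M\big(\mathcal E'(s)+s^2L^2\big).
\]
Multiply by $e^{-s/M}$ and integrate up to $r_\T$. The term at $r_\T$ is negligible by \eqref{glob} and \eqref{large}. We get $\mathcal E(s)\le Ms^2L^2$ for $1\le s\le L+2$.

{\bf Step 3:} {\it The sharp bound.}

Let $1\le s\le L+1$ and $\beta(s)\le ML^4$. Then $|u|\ge\frac12$ on $\partial B_s$, and $\mathcal E(s)+\int_{B_s}b^2\le ML^4$. Apply Lemma \ref{ball} to the radial extension, with $\eps'=C\eps$ chosen so that $(1-\rho)^2/\eps'^2\le W/\eps^2$. Subtracting the result from \eqref{comp}, we obtain
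\[
\frac12\int_{B_s\setminus Z}e+\frac14P+\frac12\int_{B_s}b^2\le M(\beta+s^2)+C|n|^{4/3}.
\]
By \eqref{deg} and Young's inequality,
\begin{equation}\label{sharp}
\int_{B_s\setminus Z}e+P(s)+\int_{B_s}b^2\le M\big(\beta(s)+s^4\big).
\end{equation}
Let $t_k$ be the essential infimum of $\beta$ on $[k,k+1]$, and let $S_k=\sum_{0\le i<k}t_i$. By Step 2, $S_{k+1}\le ML^4$ for $k\le L$. The radii of the circles that meet $Z$ have measure at most $\frac14$. Choosing $s\in[k,k+1]$ with $\beta(s)\le t_k+1$ in \eqref{sharp}, we find $S_k\le M(t_k+k^4)$. That is,
\[
S_k\le\frac M{M+1}S_{k+1}+k^4\qquad(1\le k\le L).
\]
Iteration gives $S_3\le M$. So $\beta(s)\le M$ for some $s\in[2,3]$, and \eqref{T1} follows from \eqref{comp} and \eqref{sharp}.

Finally, vary $u$ in this disc with $A$ fixed. The difference $\cG-F$ is a function of $\rho$ which is locally Lipschitz in $L^2(B_s)$ with constant $ML^2$. Hence $|\partial_uF[\phi]|\le ML^2\|\ip u\phi\|_2$ for all test functions $\phi$. The Riesz representation theorem gives \eqref{T2}.
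\end{proof}

\section{The periodic case}\label{per}

Let $(u,A)$ be a tame sequence, and let $X$ and $s_0$ be given by Proposition \ref{struct}. In this section $C$ and $\kappa$ may depend on the sequence, but $C_0$ and $\kappa_0$ depend only on $p$ and $q$.

We first glue copies of the crystal around the points of $X$. Fix $\zeta\in C_c^\infty(B_{0.7\ell})$ with sixfold symmetry and $\sum_{k\in\Lambda}\zeta(\cdot-k)=1$. For a function or vector field $h$, let $h^x$ be its image under the frame $\sigma_x$. Put $\zeta_x=\zeta^x$ if $x$ is regular, and $\zeta_x=\chi(4(\cdot-x)/s_0)$ otherwise. Define
\begin{gather*}
f_X=1+\sum_y\zeta_y(f_*-1)^y,\qquad a_X=\nabla^\perp H_X+\sum_y\zeta_y(a_*-\nabla^\perp H)^y,\\
\Psi_X=H_X+\sum_y\zeta_y(\Psi_*-H)^y .
\end{gather*}
Let $\rho_X=f_X^2$, $j_X=\rho_Xa_X$, and $b_X=-\curl a_X/2\pi$ away from $X$. If $X$ is a rigid image of $\Lambda$, these are the fields of the crystal. In general, on the disc $B'_x=B(x,s_0/4)$,
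\begin{equation}\label{core}
f_X=f_*^x,\qquad a_X=a_*^x+\nabla^\perp h_x,\qquad \Psi_X=\Psi_*^x+h_x,\qquad 2\pi(\rho_X-b_X)=\Delta h_x,
\end{equation}
where $h_x=H_X-H^x$ is smooth. The errors in the equations \eqref{EL} are
\[
r_1=-\frac{\Delta f_X}{f_X}+|a_X|^2+\frac{W'(\rho_X)}{\eps^2}+4\pi\Psi_X-2\mu_*,\qquad r_2=j_X-\nabla^\perp\Psi_X .
\]
We shall expand the Lagrangian
\[
\mathcal L(u,A)=F(u,A)+2\pi\int_\T\Psi_X(\rho-b)-\mu_*\int_\T(\rho-1).
\]
Its value at the glued fields is $\mathcal L_X=\int_\T\mathsf l_X$, where
\[
\mathsf l_X=\tfrac12|\nabla f_X|^2+\tfrac12\rho_X|a_X|^2+\frac{W(\rho_X)}{2\eps^2}+2\pi\Psi_X(\rho_X-b_X)-\mu_*(\rho_X-1).
\]

\begin{lem}\label{glue}
With $\cD$ the defect of $X$, we have
\begin{gather}
\sum_x\|h_x\|^2_{C^2(B_x')}\le C\cD,\qquad \eps^2\|f_Xr_1\|_2^2+\|r_2\|_2^2=o(1)\cD,\label{g1}\\
\int_\T\sd_R(\rho_X;y)\,dy\le CLR^{10}\cD,\label{g2}\\
\mathcal L_X=e_*\#X+\pi I_\psi(X)+o(1)\cD,\label{g3}\\
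\Big|\int_\T\Psi_Xg\Big|\le C_0\mathcal P(g)+C_0\cD^{1/2}\|g\|_2 .\label{g4}
\end{gather}
\end{lem}

\begin{proof}
Put $d_x^2=\min\{1,\sum_y\langle x-y\rangle^{-3}\delta(y)\}$. For $z\in\T$ let $d(z)=d_x$, with $x$ a nearest point of $X$, if $\dist(z,X)<\ell$. Otherwise let $d(z)=1$. Since $X$ is separated, \eqref{void} gives
\[
\sum_xd_x^2+\int_\T d^2\le C\cD .
\]
By Lemma \ref{rigid}, in the range $\langle k\rangle^4d_x\le\kappa$ the set $X$ consists of points $\sigma_x(k+w_k)$ with $|w_k|\le C\langle k\rangle^4d_x$. The rapid decay of $G$ then gives $\|h_x\|_{C^2(B'_x)}\le Cd_x$. When $d_x$ is small, the same bound holds for $H_X-H^x$ on $B_\ell(x)\setminus\bigcup B'_y$.

On $B_x'$, \eqref{EL} and \eqref{core} give
\[
r_1=2a_*^x\cdot\nabla^\perp h_x+|\nabla h_x|^2+4\pi h_x,\qquad r_2=(\rho_*^x-1)\nabla^\perp h_x .
\]
So $\|f_Xr_1\|_{L^2(B_x')}\le C\sqrt L\,d_x$ and $\|r_2\|_{L^2(B_x')}\le C\eps d_x$. Outside these discs, $\eps r_1$ and $r_2$ are functions of the nearby points of $X$ and of $(H_X,\nabla H_X)$. By Proposition \ref{crys}(iii), these functions and their Lipschitz constants are $o(1)$. They vanish when $X$ is a rigid image of $\Lambda$, so they are $o(1)\,d(z)$. This proves \eqref{g1}.

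If $R^4d(z)\le\kappa$, the frames in $B_{R+2}(z)$ differ by $O(R^4d(z))$ from those of one lattice. As $\|\nabla f_*\|_2^2\le CL$, we get $\sd_R(\rho_X;z)\le CLR^{10}d(z)^2$. For the other $z$ this bound is trivial, and \eqref{g2} follows.

For \eqref{g3} we compare $\mathsf l_X$ with $\mathsf l_X^0=\frac12|\nabla H_X|^2+H_X(2\pi+\Delta H_X)$, defined away from $X$. There $\Delta H_X=-2\pi\sum_ym(\cdot-y)$, and Green's formula gives
\[
\mathcal L^0_X:=\lim_{t\to0}\Big(\int_{\dist(\cdot,X)>t}\mathsf l_X^0+\pi\#X\log t\Big)=\pi I_\psi(X)+\mathrm{const}\cdot\#X .
\]
We write $\mathcal L_X-\mathcal L_X^0$ as a sum over the points of $X$. Let $\chi_x=\chi(8(\cdot-x)/s_0)$. By \eqref{core}, the part with weight $\chi_x$ equals a number depending only on $(\eps,\eta,s_0)$, plus
\[
\int\chi_x\Big(\nabla(\Psi_*-H)^x\cdot\nabla h_x+\tfrac12(\rho_*^x-1)|\nabla h_x|^2+(\Psi_*-H)^x\Delta h_x\Big).
\]
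Its coefficients tend to zero in $L^1$. The remaining density $(1-\sum_y\chi_y)(\mathsf l_X-\mathsf l_X^0)$ is supported within distance $0.7\ell$ of $X$. We share it among the points with the weights $\chi(\cdot-x)/\sum_y\chi(\cdot-y)$. By Proposition \ref{crys}(iii) and $\eps\mu_*\to0$, each share is $o(1)$ in $C^2$ as a function of the nearby points and of the derivatives of $H_X$ up to order two.

The sum $\Phi(x,X)$ of these two variable contributions depends on distant points only through $H_X$. Let $\Phi_l$ be obtained by replacing $G$ by $\chi(2^{-l}\cdot)G$ in $H_X$. Then $\Phi_0$ is a site function of size $o(1)$. The difference $\Phi_{l+1}-\Phi_l$ is a site function of range $C2^l$ and size $o(1)2^{-lk}$, for any fixed $k$. Lemma \ref{null} now shows that $\mathcal L_X-\pi I_\psi(X)$ is a constant times $\#X$, up to an error $o(1)\cD$. Taking $X=\Lambda$ identifies the constant as $e_*$.

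For \eqref{g4}, note that for small $\eps$
\[
\|\Psi_X\|_{L^2(B_1(z))}\le1+C_0\sum_y\langle z-y\rangle^{-3}.
\]
Regular points are at mutual distances at least $1$, so they contribute at most $C_0$. The number $n'(z)$ of irregular points in $B_{1/4}(z)$ satisfies $\int n'^2\le C_0\cD_0$. By Young's inequality, their contribution has $L^2$ norm at most $C_0\cD_0^{1/2}$. It remains to apply the Cauchy--Schwarz inequality on $B_1(z)$ and to integrate in $z$.
\end{proof}

We next compare $(u,A)$ with the glued fields. Let $T$ be large, $B_x=B(x,T\eps)$ and $\Omega=\T\setminus\bigcup B_x$. By Propositions \ref{struct} and \ref{crys}, the quantity $|f-1|+|f_X-1|+\eps|a_X|$ is as small as we wish on $\Omega$, if $T$ is large and then $\eps$ is small. Put $\tilde\rho=\rho-\rho_X$ on $\T$ and $\tilde a=a-a_X$ on $\Omega$.

On $B(x,2T\eps)$ the glued fields come from the configuration $U=u_*^x$, $A_X=A_*^x-\nabla^\perp h_x$. We adjust the constant phase of $U$ so that its blow-up $\hat U$ tends to $V$. Choose the gauge of $(u,A)$ on this disc so that $\alpha=A-A_X$ is divergence free and tangent to the boundary. Since $\curl\alpha=2\pi(g+\tilde\rho)+\Delta h_x$,
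\begin{equation}\label{alpha}
\|\hat\alpha\|_{H^1(B_{2T})}\le C\eps\big\||g|+|\tilde\rho|+|\Delta h_x|\big\|_{L^2(B(x,2T\eps))}.
\end{equation}
By Proposition \ref{struct}, we can fix the constant phase of $u$ so that $v_x=\hat u-\hat U$ tends to zero in $C^0\cap H^1(B_{2T})$, uniformly in $x$, and $\int_{B_T}\ip{i\hat U}{v_x}=0$. Both $|\hat u|^2$ and, by symmetry, $|\hat U|^2$ are orthogonal to $\nabla\chi$. With $\|\cdot\|$ the norm of $H^1(B_T)$, we thus have
\begin{equation}\label{orth}
\Big|\int_{B_T}\ip{iV}{v_x}\Big|+\Big|\int_{B_T}\ip V{v_x}\nabla\chi\Big|=o(1)\|v_x\| .
\end{equation}
Define
\[
\cQ=\cQ_\Omega+\sum_x\|v_x\|^2,\qquad \cQ_\Omega=\int_\Omega|\nabla(f/f_X)|^2+|\tilde a|^2+\eps^{-2}\tilde\rho^2 .
\]
Note that $\|\tilde\rho\|_{L^2(\T)}^2\le C\eps^2\cQ$.

\begin{lem}\label{expand}
For a suitable $T$, we have $\mathcal L(u,A)\ge\mathcal L_X+\kappa\cQ-o(1)\big(\cD+\|g\|_2^2\big)$.
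\end{lem}

\begin{proof}
Let $\mathsf n$ be the outer normal of $B_x$. On $B(x,2T\eps)\setminus B_x$ put $w=u/U$ and $\vartheta=\arg w$, so that $\tilde a=\nabla\vartheta-\alpha$. We split $\mathcal L(u,A)-\mathcal L_X$ into three parts.

{\it The term containing $b$.} Extend $\vartheta$ into $B_x$ as an $H^1$ function, and extend $\tilde a$ by $\nabla\vartheta-\alpha$. Then $\curl\tilde a=-2\pi(b-b_X)$ on $\T$. Therefore
\begin{equation}\label{e1}
-2\pi\int_\T\Psi_X(b-b_X)=-\int_\Omega\nabla^\perp\Psi_X\cdot\tilde a+\sum_x\Big(\int_{B_x}\nabla^\perp\Psi_X\cdot\alpha-\int_{\partial B_x}\vartheta\,\nabla^\perp\Psi_X\cdot\mathsf n\Big).
\end{equation}

{\it The other terms on $\Omega$.} We use the splitting of Lassoued and Mironescu \cite{LM},
\[
|\nabla f|^2-|\nabla f_X|^2=\rho_X|\nabla(f/f_X)|^2+\dv\Big(\tilde\rho\,\frac{\nabla f_X}{f_X}\Big)-\tilde\rho\,\frac{\Delta f_X}{f_X}.
\]
It shows that these terms contribute exactly
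\begin{equation}\label{e2}
\int_\Omega\Big(\mathsf q+\tfrac12r_1\tilde\rho+j_X\cdot\tilde a\Big)-\frac12\sum_x\int_{\partial B_x}f_X\partial_{\mathsf n}f_X\,(|w|^2-1),
\end{equation}
where
\[
\mathsf q=\tfrac12\rho_X|\nabla(f/f_X)|^2+\tfrac12\rho|\tilde a|^2+\tilde\rho\,a_X\cdot\tilde a+\frac{W(\rho)-W(\rho_X)-W'(\rho_X)\tilde\rho}{2\eps^2}.
\]
Since $\eps|a_X|$ is small, \eqref{W} gives $\int_\Omega\mathsf q\ge\kappa_0\cQ_\Omega$ for all large $T$.

{\it The other terms on $B_x$.} With $D_X=\nabla-iA_X$, let
\begin{align*}
r_3&=-D_X^2U+\big(\eps^{-2}W'(\rho_X)+4\pi\Psi_X-2\mu_*\big)U\\
&=-2i\nabla^\perp h_x\cdot(\nabla-iA_*^x)U+\big(|\nabla h_x|^2+4\pi h_x\big)U .
\end{align*}
Then $\|r_3\|_{L^2(B_x)}\le C\|h_x\|_{C^1}$. In the blow-up, $\hat U\to V$ in $C^1$, $\hat A_X\to0$ uniformly, and $\eps^2(2\pi\Psi_X-\mu_*)\to0$ in $L^2$. By Taylor's formula the contribution of $B_x$ is
\begin{equation}\label{e3}
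\begin{split}
&\int_{B_x}\big(\ip{r_3}{u-U}-j_X\cdot\alpha\big)+\int_{\partial B_x}\big(f_X\partial_{\mathsf n}f_X(\operatorname{Re}w-1)+j_X\cdot\mathsf n\,\operatorname{Im}w\big)\\
&\quad+\frac12\int_{B_T}\big(|\nabla v_x|^2+W_q'(f_0^2)|v_x|^2+2W_q''(f_0^2)\ip V{v_x}^2\big)\\
&\quad+o(1)\|v_x\|^2+O\big(\|\hat\alpha\|\|v_x\|+\|\hat\alpha\|^2\big).
\end{split}
\end{equation}

Now add \eqref{e1}, \eqref{e2} and \eqref{e3}. The integrands on $\partial B_x$ combine to
\[
-\tfrac12f_X\partial_{\mathsf n}f_X|w-1|^2+j_X\cdot\mathsf n\,(\operatorname{Im}w-\vartheta)+\vartheta\,r_2\cdot\mathsf n .
\]
The first term completes $\frac12Q_T(v_x)$, up to $o(1)\|v_x\|^2$. The second contributes $o(1)\|v_x\|^2$, because the current of $V$ is tangential and so $\eps j_X\cdot\mathsf n\to0$. The third contributes $O(\eps\|h_x\|_{C^1}\|v_x\|)$. The other linear terms combine to
\[
\int_\Omega\big(\tfrac12r_1\tilde\rho+r_2\cdot\tilde a\big)+\sum_x\int_{B_x}\big(\ip{r_3}{u-U}-r_2\cdot\alpha\big).
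\]
By \eqref{g1}, \eqref{alpha} and $\|u-U\|_{L^2(B_x)}\le\eps\|v_x\|$, we arrive at
\[
\mathcal L(u,A)-\mathcal L_X\ge\kappa_0\cQ_\Omega+\frac12\sum_xQ_T(v_x)-o(1)\big(\cQ+\cD+\|g\|_2^2\big).
\]
We have $2\ip V{v_x}=|\hat u|^2-|\hat U|^2+o(1)|v_x|$. The trace inequality on $B_{T+1}\setminus B_T$ therefore gives
\[
\sum_x\int_{\partial B_T}\ip V{v_x}^2\le C_0\cQ_\Omega+o(1)\cQ,
\]
with $C_0$ independent of $T$. Choose $T$ by Lemma \ref{coer} with $\delta=\kappa_0/C_0$. That lemma and \eqref{orth} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{strong} and \ref{main}]
The constant $K$ is fixed below in terms of $C_0$ and $\kappa_0$. Suppose that Theorem \ref{strong} fails for this $K$. Then along a sequence $(\eps,\eta)\to0$ there are minimizers of $\cG$ which satisfy $\cG\le Ne_*$ and \eqref{large} and are not crystals. They are tame by Lemma \ref{tame}. Since $\int b=\#X$,
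\[
\cG=\mathcal L+2\pi\int\Psi_Xg+\mu_*\mathsf m+L^2|\mathsf m|-\pi L(\#X-N)+K\mathcal P(g)-\eps R^{-10}\int\sd_R(\rho;y)\,dy .
\]
Lemma \ref{expand}, \eqref{g3} and Proposition \ref{stab} give
\[
\mathcal L\ge e_*\#X+\kappa_0\cD+\kappa\cQ-C_0\fn-o(1)\|g\|_2^2 .
\]
We have $|e_*-\pi L|\le C_0$, $|\mu_*|\le C_0L$ and $\fn\le|\mathsf m|+C_0\mathcal P(g)$. By \eqref{g4},
\[
2\pi\Big|\int\Psi_Xg\Big|\le\frac{\kappa_0}2\cD+C_0\mathcal P(g).
\]
Also $\sd_R(\rho;y)\le2\sd_R(\rho_X;y)+2\|\tilde\rho\|^2_{L^2(B_R(y))}$. So by \eqref{g2}, the last term of $\cG$ is $o(1)(\cD+\cQ)$. For small $\eps$ we conclude that
\[
\cG\ge Ne_*+\kappa(\cD+\cQ)+(K-C_0)\mathcal P(g)+\tfrac12L^2|\mathsf m| .
\]
The constant $C_0$ does not depend on $K$, so we may take $K=C_0+2$. Then $\cD$, $\cQ$ and $g$ all vanish. By Lemma \ref{rigid}, $X$ is a rigid image of $\Lambda$, so the glued fields are those of a crystal. By \eqref{alpha}, $\alpha=0$. Thus $(u,A)$ has the density, current and curvature of this crystal, and is gauge equivalent to it. This is a contradiction.
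\end{proof}

\section{The box and the whole plane}\label{app}

In this section $\eps$ and $\eta$ are fixed as in Theorem \ref{strong}, and the constants may depend on them. Let $Q$ be a square of large side $s$, and let $\Sigma$ be the set of its points within distance $2$ of $\partial Q$.

\begin{lem}\label{local}
\begin{itemize}
\item[(i)] If $b=\rho$ on $Q$, then
\[
\int_Qe\ge e_*|Q|+\eps R^{-10}\int_Q\sd_R(\rho;y)\,dy-C\Big|\int_Q(\rho-1)\Big|-C\int_\Sigma(1+e).
\]
\item[(ii)] There is $u\in H_0^1(Q)$, with $\int\rho=|Q|$ and $b=\rho$, such that $\int_Qe\le e_*|Q|+Cs$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\omega$ be a cut-off function equal to $1$ on $Q\setminus\Sigma$ and to $0$ within distance $1$ of $\partial Q$.

(i) Identify the opposite sides of $Q$. Add to $\rho$ a bump of mass at most $1$, supported where $\omega=0$, to obtain a function $b'$ with integer integral. Some connection $A'$ on this torus has curvature $2\pi b'$. On the support of $\omega$ it is gauge equivalent to $A$, so $\omega u$ defines a section. Apply Theorem \ref{strong} to $(\omega u,A')$. The function $g$ is supported in $\Sigma$, and $\rho+\rho^2\le C(1+e)$. The integrand $\sd_R$ has changed only on a set of area $CRs$. This gives (i).

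(ii) Split $2\pi(\omega^2-1)\rho_*$ into four pieces, each supported along one side of $Q$, and integrate each outwards in the normal direction. This produces a bounded field $\alpha$, supported in $\Sigma$, such that $\curl(A_*+\alpha)=2\pi\omega^2\rho_*$ on $Q$. The configuration $(\omega u_*,A_*+\alpha)$ has mass $|Q|+O(s)$ and energy $e_*|Q|+O(s)$. Make this construction on a square of side $s'=s+O(1)$, chosen so that the mass is exactly $s^2$. Then apply the dilation $u\mapsto tu(t\,\cdot)$, $A\mapsto tA(t\,\cdot)$ with $t=s'/s$. It preserves the mass and the relation $b=\rho$, and it changes the energy by $O(s)$.
\end{proof}

Since $Q$ is simply connected, the potential in (ii) is gauge equivalent on $Q$ to any other potential with the same curvature there. This applies to the potential generated in the plane by $u$ together with any mass outside $Q$.

\begin{proof}[Proof of Theorem \ref{box}]
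Lemma \ref{local}(ii) gives the upper bound for the energy. Apply Lemma \ref{local}(i) on the concentric square of side $\sqrt N+4$, where $u_c$ vanishes on $\Sigma$. Both errors are $O(\sqrt N)$, and the two estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Put $\mathsf e=(e_*+\pi\gamma)/4\pi$. In the original variables, the crystal of density $\varrho$ has energy $\mathsf e\varrho^2$ per unit area. Approximate a minimizer of $\mathcal T$ by a probability density which is constant on finitely many disjoint squares, and use Lemma \ref{local}(ii) in each of them. This gives the upper bound $c^2(\min\mathcal T+o(1))$.

Let $u_c$ be almost minimizing and $\rho_c=|u_c|^2/c$. We have $E(u_c)\ge\frac\gamma4c^2\|\rho_c\|_2^2$, and the Hardy--Littlewood--Sobolev inequality gives $\mathcal N(\rho_c)\ge-C\|\rho_c\|_2$. Hence $E(u_c)\le Cc^2$ and $|\mathcal N(\rho_c)|\le C$.

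Tile the plane by squares of side $h=c^{-1/8}$, and let $\bar\rho_c$ be the function equal on each square to the average of $\rho_c$. On the squares where $\bar\rho_c\ge h$, apply Lemma \ref{local}(i) after the scaling \eqref{scal} with $\varrho=c\bar\rho_c$. The first error vanishes. The strips $\Sigma$ have width $O(c^{-7/16})=o(h)$, so for a suitable translate of the tiling they carry energy $o(c^2)$. The other squares contribute at most $h$ to $\int\bar\rho_c^2$. Thus
\[
c^{-2}E(u_c)\ge\int\bar\rho_c^2\Big(\mathsf e+\frac{\eps}{4\pi R^{10}}\,\sd_R\big(u_c;y,c\bar\rho_c(y)\big)\Big)dy-o(1).
\]
Moreover $\mathcal N(\bar\rho_c)=\mathcal N(\rho_c)+o(1)$. For the attraction this follows from $\|\rho_c-\bar\rho_c\|_{\dot H^{-1/2}}\le Ch^{1/2}\|\rho_c\|_2$. This proves the lower bound. It also shows that $\bar\rho_c$ is a minimizing sequence for $\mathcal T$, and that $\int\bar\rho_c^2\,\sd_R(u_c;y,c\bar\rho_c)\,dy\to0$ for every $R$.

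Minimizing sequences of $\mathcal T$ are compact in $L^2$ up to translations. For the trap this follows from convexity. For the attraction, the infimum at mass $t$ is $t^2$ times the infimum at mass one, which is negative. It is therefore strictly subadditive, and \cite[Section II]{Li} applies. So $\bar\rho_c\to\rho_{\rm TF}$ in $L^2$, and $\rho_c\to\rho_{\rm TF}$ weakly. Finally, $|u_*|^2$ is uniformly continuous and $\bar\rho_c/\rho_{\rm TF}\to1$ in measure for $\rho_{\rm TF}\,dy$. We may therefore replace $\bar\rho_c$ by $\rho_{\rm TF}$ in $\sd_R$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{class}]
If $d=0$, the Pohozaev identity gives $\int_{B_r}W_q\le Cr\int_{\partial B_r}(|\nabla u|^2+W_q)$. The right side tends to zero along a sequence of radii. So $|u|=1$ and $u$ is harmonic, hence constant.

If $d=1$, translate a zero of $u$ to the origin and put $w=u/f_0$. Then
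\[
\Delta w+2\frac{f_0'}{f_0}w_r+\frac w{r^2}=f_0^{q-2}W_q'(|w|^2)w .
\]
Let
\[
\mathcal B(r)=\int_0^{2\pi}\big(|w_\theta|^2-|w|^2-r^2|w_r|^2+r^2f_0^{q-2}W_q(|w|^2)\big)d\theta .
\]
Multiplying the equation by $r^2w_r$, we find
\[
\mathcal B'(r)=\int_0^{2\pi}\Big(4r^2\frac{f_0'}{f_0}|w_r|^2+(r^2f_0^{q-2})'\,W_q(|w|^2)\Big)d\theta\ge0 .
\]
As $r\to0$, $rw_r\to0$ and $w$ tends in $C^1(d\theta)$ to a combination of $e^{\pm i\theta}$. Hence $\mathcal B(0+)=0$.

For large $r$ write $u=fe^{i(\theta+\vartheta)}$ with $\vartheta$ single valued. Then
\[
|\nabla u|^2=|\nabla(ue^{-i\theta})|^2+r^{-2}(1+2\vartheta_\theta)+r^{-2}(f^2-1)(1+2\vartheta_\theta).
\]
Since $f^2-1\in L^2$, the energy bound shows that $\nabla(ue^{-i\theta})$ is square integrable near infinity. Also $W_q(|w|^2)$ is integrable there. So $\liminf_{r\to\infty}\mathcal B(r)\le0$, and $\mathcal B'=0$. Thus $w$ does not depend on $r$, has modulus one and degree one, and is a combination of $e^{\pm i\theta}$. This forces $w=e^{i(\theta+\theta_0)}$.
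\end{proof}

\begin{proof}[Proof of Lemma \ref{coer}]
The left side is a compact perturbation of $\|v\|^2_{H^1}$. So it suffices to show that it is positive for $v\ne0$ when the two integrals on the right vanish. Write $v=V(w_1+iw_2)$. If $v$ vanishes near the origin, the equation for $f_0$ gives
\[
Q_T(v)=\int_{B_T}f_0^2\Big(|\nabla w_1|^2+|\nabla w_2|^2+\frac4{r^2}w_1\partial_\theta w_2+2f_0^2W_q''(f_0^2)w_1^2\Big).
\]
Such $v$ are dense, and the lower bounds below extend to all $v$ by Fatou's lemma.

The form splits over the angular modes of $(w_1,w_2)$. For the modes $n\ne1$ we have $\int(|\partial_\theta w_1|^2+|\partial_\theta w_2|^2+4w_1\partial_\theta w_2)\,d\theta\ge0$. Their contribution is therefore positive unless $w_1=0$ and $w_2$ is constant, and the first constraint makes this constant zero.

The mode $n=1$ consists of two copies of $w_1=P\cos\theta$, $w_2=-S\sin\theta$. The translation $\partial_1V$ gives the positive solution $(P_0,S_0)=(f_0'/f_0,1/r)$ of the associated linear system. Writing $P=P_0\xi_1$ and $S=S_0\xi_2$, we obtain
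\[
\frac1\pi Q_T=\mathcal I-\frac{f_0(T)^2}{T^2}\xi_2(T)^2+Tf_0(T)^2\frac{P_0'(T)}{P_0(T)}P(T)^2,
\]
where
\[
\mathcal I=\int_0^T\Big(f_0'^2\xi_1'^2+\frac{f_0^2}{r^2}\xi_2'^2+\frac{2f_0f_0'}{r^3}(\xi_1-\xi_2)^2\Big)r\,dr .
\]
The second constraint makes $\xi_1$ vanish somewhere in $[1,2]$, so $|\xi_2(2)|\le C\sqrt{\mathcal I}$. Hence, as $T\to\infty$,
\[
|\xi_2(T)|\le\Big(C+\Big(\int_2^T\frac{r\,dr}{f_0^2}\Big)^{1/2}\Big)\sqrt{\mathcal I}=\Big(\frac1{\sqrt2}+o(1)\Big)T\sqrt{\mathcal I}.
\]
The first two terms of $Q_T/\pi$ thus add up to at least $\mathcal I/4$ for large $T$.

Finally, $P_0'(T)/P_0(T)\ge-\delta/2$ for arbitrarily large $T$. Otherwise $f_0'$ and $1-f_0$ would decay exponentially, and the equation for $f_0$ would give $(rf_0')'\ge1/(2r)$ for large $r$, which is absurd. For such $T$, the last term is absorbed by $\delta\int_{\partial B_T}\ip Vv^2=\pi\delta Tf_0(T)^4P(T)^2$. Since $\mathcal I=0$ forces $\xi_1=\xi_2=0$, the proof is complete.
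\end{proof}

\end{document}
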